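# The packing dimension of Furstenberg sets exceeds the sharp Hausdorff bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ren and Wang proved that for $0<s<t<2-s$ the least Hausdorff dimension of a planar $(s,t)$-Furstenberg set is $(3s+t)/2$. We show that the infimum of the packing dimensions is strictly larger throughout this range. The gap is bounded above and below by powers of the distance from $(s,t)$ to the boundary of the range.

## 1. Introduction

A set $E\subset\mathbb R^2$ is an *$(s,t)$-Furstenberg set* if the lines $\ell$ with $\dim_H(E\cap\ell)\ge s$ form a set of Hausdorff dimension at least $t$. Let $\mathfrak p(s,t)$ be the infimum of the packing dimensions of such sets.

**Previous results.** Orponen [O1] proved the packing bound $2s+c(s)$ for classical Furstenberg sets ($t=1$) with $1/2<s<1$. Shmerkin [S] proved $\mathfrak p(s,t)\ge s+t/2+c(s,t)$ for $s\le1/2$ and $2s<t<2$. These bounds were extended to Hausdorff dimension in [OS1, SW]. Building on Orponen and Shmerkin [OS2], Ren and Wang [RW] then proved
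$$\dim_H E\ge\min\Big\{s+t,\ \frac{3s+t}2,\ s+1\Big\}.\tag{1.1}$$
This is sharp for Hausdorff dimension; the middle term comes from Wolff's example [Wo]. To my knowledge, (1.1) is also the best known lower bound for $\mathfrak p(s,t)$. Fraser [F] solved a different problem, in which the hypotheses also use packing dimension.

Products of self-similar sets and intervals give $\mathfrak p(s,t)\le s+\min\{t,1\}$. So (1.1) is sharp for packing dimension when $t\le s$ or $t\ge2-s$. We improve it in every other case.

**Theorem 1.** *There are absolute constants $c_0,C>0$ with the following property. Let $0<s<t<2-s$ and $\kappa=\min\{s,\frac{t-s}2,1-\frac{s+t}2\}$. Then*
$$\frac{3s+t}2+c_0\kappa^{128}\ \le\ \mathfrak p(s,t)\ \le\ \frac{3s+t}2+C\kappa^{1/4}.$$

In particular, for $0<\alpha<1$, every $\alpha$-Furstenberg set in the sense of [S] satisfies
$$\dim_P E\ \ge\ \tfrac12+\tfrac32\alpha+c_1\big(\alpha(1-\alpha)\big)^{128}$$
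with an absolute constant $c_1>0$. The exponents have not been optimised.

**Outline.** Suppose (1.1) is almost attained at all scales. In §3 we obtain a random line $y=ax+b$ and a random point on it. We measure the conditional information in the first $k$ binary digits of $x$, $a$ and $y$ by functions $X(k),A(k),B(k)$, which are nearly linear on long intervals. In §4 we derive from [RW] an inequality between these functions that resembles Mann's theorem on sumsets. In §5 we use it to propagate linearity down to intervals of bounded length, with no accumulation of errors. In §6 Hochman's inverse theorem shows that $B$ has slope almost $1$ on many such intervals, which is a contradiction. The upper bound is proved in §7.

The use of the inverse theorem on two nearby directions in §6 adapts an idea of Wu [Wu] and Orponen [O2]. Anisotropic cells of point–line pairs like ours appear in [CPZ]. The example in §7 is related to the single-scale examples of Orponen and Ren [OR].

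**Conventions.** Put
$$\sigma=\frac{t-s}2,\qquad\gamma=s+\sigma,$$
so that $\kappa=\min\{s,\sigma,1-\gamma\}$, $t=\gamma+\sigma$ and $(3s+t)/2=s+\gamma$. Let $\theta$ be the power of $2$ with $c\kappa\le\theta<2c\kappa$, where $c$ is a small absolute constant, and put $\varepsilon=\theta^{128}$. Constants in $O(\cdot)$ are absolute unless indicated. Logarithms are in base $2$. For a real random variable $z$ we write $z_k=2^{-k}\lfloor2^kz\rfloor$, and likewise coordinatewise for vectors.

## 2. Preliminaries

### 2.1. Pointwise information

For finitely valued random variables $U,V$, let $\iota(U\mid V)$ be the random variable $-\log\mathbb P(U=u\mid V=v)$, evaluated at $(u,v)=(U,V)$. It is nonnegative, satisfies the chain rule exactly, and has expectation $H(U\mid V)$. Shannon mutual information is denoted by $I$.

Write $Y\preceq Z$ if $\mathbb P(Y>Z+\lambda)\le C2^{-\lambda/C}$ for all $\lambda\ge0$, with $C$ absolute. Boundedly many such relations can be added or chained, and $Y\preceq Z$ implies $\mathbb E(Y-Z)_+=O(1)$.

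Since $\mathbb E\,2^{\iota(U\mid V,V')-\iota(U\mid V)}\le1$, we have $\iota(U\mid V,V')\preceq\iota(U\mid V)$. If $V$ determines $U$ up to $K$ choices, then $\mathbb E\,2^{\iota(U\mid V)}\le K$, so $\iota(U\mid V)\preceq\log K$.

Suppose that $V'$ determines $V$, and $(U,V,V')$ determines $U'$, each up to $K$ choices. Expanding $\iota(V,U,U'\mid V')$ by the chain rule gives
$$\iota(U'\mid V')\preceq\iota(U\mid V)+2\log K.\tag{2.1}$$
We say "essentially determines" when $K=O(1)$.

### 2.2. The two theorems we use

A family of dyadic $\delta$-squares is a *$(\delta,\tau,K)$-set* if every ball of radius $r\in[\delta,1]$ meets at most a proportion $Kr^\tau$ of them. Put
$$\phi(\xi,\tau)=\min\{\tau,(\xi+\tau)/2,1\}.$$

**Theorem A** ([RW, Theorem 4.1], after point–line duality). *Given $\xi\in(0,1]$, $\tau\in(0,2]$ and $\zeta>0$, there is $\eta_0>0$ such that the following holds for small dyadic $\delta$. Let $\mathcal L$ be a $(\delta,\tau,\delta^{-\eta_0})$-set in $[0,1)^2$. For each $\Lambda\in\mathcal L$, let $\mathcal P(\Lambda)$ be a $(\delta,\xi,\delta^{-\eta_0})$-set of $M$ squares in $[0,1)\times[0,2)$, each meeting some line $y=ax+b$ with $(a,b)\in\Lambda$. Then $|\bigcup_\Lambda\mathcal P(\Lambda)|\ge M\delta^{\zeta-\phi(\xi,\tau)}$.*

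**Theorem B** ([H, Theorem 2.7]). *Given $\theta>0$ and $M\in\mathbb N$, there is $\delta_0>0$ such that the following holds for large $w$. Let $U,V\in[0,1)$ be independent, with $H((U+V)_w)<H(U_w)+\delta_0w$. Then there are disjoint $J_1,J_2\subset\{1,\dots,w\}$ with $|J_1\cup J_2|>(1-\theta)w$ such that:*

- *for $r\in J_1$, with probability $>1-\theta$, the entropy of $U_{r+M}$ given the value of $U_r$ exceeds $(1-\theta)M$;*
- *for $r\in J_2$, with probability $>1-\theta$, the entropy of $V_{r+M}$ given the value of $V_r$ is less than $\theta M$.*

Call the event in the first item *saturation*. The chain rule gives $\sum_{r=1}^wH(V_{r+M}\mid V_r)\ge M(H(V_w)-M)$. Hence, under the hypotheses of Theorem B, for $w\ge M/\theta$ and $r$ uniform in $\{1,\dots,w\}$,
$$\mathbb P(\text{saturation})\ge H(V_w)/w-5\theta.\tag{2.2}$$

### 2.3. Random incidences

A *random incidence* is a random pair $(\ell,x)$ with $\ell=(a,b)\in[0,1)^2$ and $x\in[0,1)$. We put $y=ax+b$, $p=(x,y)$ and
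$$g(r)=\iota(\ell_r)-\iota(\ell_r\mid p_r)=\iota(p_r)-\iota(p_r\mid\ell_r).$$

**Lemma 2.** *Given $\xi\in(0,1]$, $\tau\in(0,2]$ and $\zeta>0$, there are $\eta>0$ and $r_0$ such that, for every random incidence and $r\ge r_0$, the following holds outside an event of probability at most $2^{-\eta r}$. If*
$$\iota(x_h\mid\ell_r)\ge\xi h-\eta r\quad\text{and}\quad\iota(\ell_h)\ge\tau h-\eta r\qquad(0\le h\le r),$$
*then $g(r)\ge(\phi(\xi,\tau)-\zeta)r$.*

*Proof.* Put $\delta=2^{-r}$, and suppose the implication fails with probability greater than $\delta^\eta$. Failure depends only on the value $(\Lambda,\Pi)$ of $(\ell_r,p_r)$, which we view as a pair of squares. Values of probability less than $\delta^4$ have total probability $O(\delta)$. By pigeonholing, there is a set $\mathcal E$ of failing values, of probability at least $2\delta^{2\eta}$, on which $\mathbb P(\Lambda)$, $\mathbb P(\Pi)$ and $\mathbb P(\Lambda,\Pi)$ are within a factor $2$ of constants $P_1$, $P_2$ and $P_{12}$.

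Let $\mathcal L=\{\Lambda:\mathbb P(\mathcal E\mid\Lambda)\ge\delta^{2\eta}\}$. This set has probability at least $\delta^{2\eta}$, so the second hypothesis makes it a $(\delta,\tau,O(\delta^{-3\eta}))$-set. For each $\Lambda\in\mathcal L$ we can choose $M=\lceil\delta^{2\eta}P_1/(4P_{12})\rceil$ squares $\Pi$ with $(\Lambda,\Pi)\in\mathcal E$. By the first hypothesis, at most $O(\delta^{-\eta}2^{-\xi h}P_1/P_{12})$ of them share a value of $x_h$. They therefore form a $(\delta,\xi,O(\delta^{-3\eta}))$-set.

At most $2/P_2$ squares $\Pi$ occur in $\mathcal E$. For small $\eta$, Theorem A gives $2/P_2\ge M\delta^{\zeta/2-\phi(\xi,\tau)}$. Thus on $\mathcal E$,
$$g(r)=\log\frac{P_{12}}{P_1P_2}+O(1)\ge(\phi(\xi,\tau)-\zeta/2-2\eta)r-O(1).$$
This is a contradiction if $\eta<\zeta/5$ and $r$ is large. ∎

**Lemma 3.** *Let $\xi,\alpha\in(0,1]$. Lemma 2 remains true with the hypotheses*
$$\iota(x_h\mid\ell_r)\ge\xi h-\eta r\quad\text{and}\quad\iota(a_h\mid p_h)\ge\alpha h-\eta r\qquad(0\le h\le r)$$
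*and the conclusion $g(r)\ge(\min\{1,\xi+\alpha\}-\zeta)r$.*

*Proof.* Call $\lambda\in[0,1]$ *attainable* if the statement holds, for every $\zeta$, with $\lambda$ in place of $\min\{1,\xi+\alpha\}$. Since $0\preceq g(r)$, zero is attainable. The supremum $\lambda$ of the attainable numbers is attainable.

Given $\zeta$, let $\eta_1$ come from Lemma 2 with $\tau=\lambda+\alpha$, and assume the hypotheses with a much smaller $\eta$. We have $\iota(x_{h'}\mid\ell_r)\preceq\iota(x_{h'}\mid\ell_h)$ for $h\le r$. So we may use the attainability of $\lambda$ at every precision $h\in[\eta_1r/2,r]$. Outside an event of exponentially small probability, this gives
$$\iota(\ell_h)\ge g(h)+\iota(a_h\mid p_h)\ge(\lambda+\alpha)h-\eta_1r.$$
For smaller $h$ this lower bound on $\iota(\ell_h)$ is trivial. By Lemma 2, $\phi(\xi,\lambda+\alpha)$ is attainable. Hence $\lambda\ge\phi(\xi,\lambda+\alpha)$, which forces $\lambda\ge\min\{1,\xi+\alpha\}$. ∎

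**Rescaling.** For integers $u,v\ge0$, put $b^u=ax_u+b$ and $Q_{u,v}=(x_u,a_v,(b^u)_{u+v})$. Define
$$\hat x=2^u(x-x_u),\qquad\hat a=2^v(a-a_v),\qquad\hat b=2^{u+v}\big(b^u-(b^u)_{u+v}\big).$$
Conditionally on $Q_{u,v}$, this is a random incidence, which we call the *$(u,v)$-rescaling*. Its point $\hat p$ has second coordinate
$$\hat y=2^{u+v}\big(y-a_v(x-x_u)-(b^u)_{u+v}\big)\in[0,2).\tag{2.3}$$
The variables $(Q_{u,v},\hat\ell_r)$ and $Q_{u,v+r}$ determine each other, as do $Q_{0,v}$ and $\ell_v$.

## 3. Reduction to a nearly linear configuration

Suppose that an $(s,t)$-Furstenberg set $E$ has $\dim_PE<s+\gamma+(c\kappa)^{128}$. We derive a contradiction in §§3–6.

Decrease $s,t$ slightly, keeping this inequality, and define $\theta,\varepsilon$ from the new values. Cover $E$ by countably many compact sets $F$ of upper box dimension less than $s+\gamma+\varepsilon$. After a rotation we may discard vertical lines.

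For each $F$ and $K\in\mathbb N$, consider the pairs $((a,b),\nu)$ such that:

- $|a|,|b|\le K$;
- $\nu$ is a probability measure on $[-K,K]$ with $\nu(J)\le K|J|^s$ for all open intervals $J$;
- $(x,ax+b)\in F$ for all $x\in\operatorname{supp}\nu$.

These pairs form a compact set. By Frostman's lemma and countable stability, for some $F$ and $K$ its projection to the $(a,b)$-plane has dimension greater than $t$. Put a $t$-Frostman measure on this projection and select $\nu$ measurably. After an affine change of coordinates, we obtain a random incidence and a constant $C_1$ such that, for all $k$,
$$\mathbb P(\ell_k=\cdot)\le C_12^{-tk},\qquad\mathbb P(x_k=\cdot\mid\ell)\le C_12^{-sk},\qquad|\operatorname{supp}p_k|\le C_12^{(s+\gamma+\varepsilon)k}.\tag{3.1}$$

**Proposition 4.** *There is $C_0$ such that, for every large $N$, there is a random incidence with $a,b,x\in2^{-N}\mathbb Z$ and the following property. Put*
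$$X(k)=\iota(x_k\mid\ell),\qquad A(k)=\iota(a_k\mid x,y_N),\qquad B(k)=\iota(y_k\mid x).$$
*With probability at least $1-\varepsilon$, for all $0\le k\le N$,*
$$|X(k)-sk|,\ \ |\iota(x_k)-sk|\le2\varepsilon k+C_0,\tag{3.2}$$
$$|A(k)-\sigma k|,\ \ |B(k)-\gamma k|\le\theta^{30}N.\tag{3.3}$$

*Proof.* Start with the incidence in (3.1). Put $L(k)=\iota(\ell_k)$. For $j\le k$, put $S(j,k)=\iota(\ell_k\mid\ell_j,\hat p_{k-j})$, where $\hat p$ is the point of the $(0,j)$-rescaling. By Borel–Cantelli, the following hold almost surely as $k\to\infty$, uniformly in $j\le j'\le k$.

(a) Both $S(j,k)$ and $L(k)-L(j)$ are at most $2(k-j)+o(k)$.

(b) $S(j,k)\le S(j,j')+S(j',k)+o(k)$.

(c) Let $\tau\in\{t,\,t+\varepsilon^{1/2},\,t-\varepsilon^{1/4}\}$. If $L(j+h)-L(j)\ge\tau h-\log C_1$ for all $h\le k-j$, then
$$S(j,k)\le L(k)-L(j)-\tfrac{s+\tau}2(k-j)+o(k).$$

(d) $S(0,k)\ge L(k)+\iota(x_k\mid\ell_k)-(s+\gamma+\varepsilon)k-o(k)$.

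Here (a) is a counting bound. For (b), use the chain rule and (2.1): together with $\ell_{j'}$, the $(0,j)$-rescaled point at precision $k-j$ essentially determines the $(0,j')$-rescaled point at precision $k-j'$. Statement (c) is Lemma 2 for the $(0,j)$-rescaling when $k-j\ge\sqrt k$, and follows from (a) otherwise. Statement (d) follows from (3.1) and the two expressions for $g(k)$.

Comparing (d) with (c) for $j=0$ and $\tau=t$ gives
$$\iota(x_k\mid\ell_k)\le(s+\varepsilon)k+o(k).\tag{3.4}$$
By (d) and (3.1), we also have
$$S(0,k)\ge L(k)-(\gamma+\varepsilon)k-o(k).\tag{3.5}$$

Let $j$ minimise $L(j)-(t+\varepsilon^{1/2})j$ on $[0,k]$. Apply (c) on $[0,j]$ with $\tau=t$, and on $[j,k]$ with $\tau=t+\varepsilon^{1/2}$. Then (b) and (3.5) give $k-j\le2\varepsilon^{1/2}k+o(k)$. Since $L(j)\le(t+\varepsilon^{1/2})j$, we deduce from (a) and (3.1) that
$$L(k)=tk+O(\varepsilon^{1/2}k)\quad\text{for large }k.$$

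Next, given any $j\le k$, let $j'$ minimise $L(j')-(t-\varepsilon^{1/4})j'$ on $[j,k]$. The last estimate gives $j'-j=O(\varepsilon^{1/4}k)$. So (a)–(c) give the upper bound in
$$S(j,k)=\sigma(k-j)+O(\varepsilon^{1/4}k).\tag{3.6}$$
The lower bound follows from the upper bound, (3.5), and $S(j,k)\ge S(0,k)-S(0,j)-o(k)$.

The new incidence is the $(0,N)$-rescaling, conditioned on $\ell_N$, with $\hat a,\hat b,\hat x$ truncated to $N$ digits. We show that (3.2) and (3.3) hold with probability at least $1-\varepsilon$ when $\ell_N$ is also random. Some value of $\ell_N$ then works.

In the old variables, the two quantities in (3.2) are $\iota(x_k\mid\ell_{2N})$ and $\iota(x_k\mid\ell_N)$. Both are at least $sk-\log C_1$, and both are $\preceq\iota(x_k\mid\ell_k)$. Use (3.4) and a union bound over $k$, allowing the error $(\varepsilon k+C_0)/2$ in $\preceq$. This gives (3.2) with probability at least $1-\varepsilon/2$, for a constant $C_0$ independent of $N$.

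From now on $\ell,x,y$ are the new variables, while $S$ and $L$ keep their meaning. With probability tending to $1$, (2.1) gives, up to errors $o(N)$,
$$A(N)=S(N,2N),\qquad A(N)-A(k)\le S(N+k,2N),$$
$$A(k)\le\iota(\ell_k\mid x,y_k)\le S(N,N+k).$$
By (3.6), both $A(k)$ and $\iota(\ell_k\mid x,y_k)$ equal $\sigma k+O(\varepsilon^{1/4}N)$.

Finally, $\iota(\ell_k)=L(N+k)-L(N)$ and $X(N)\preceq\iota(x\mid\ell_k)\preceq\iota(x)$. So (3.2) gives
$$\iota(\ell_k\mid x)=\iota(\ell_k)+\iota(x\mid\ell_k)-\iota(x)=tk+O(\varepsilon^{1/2}N).$$
Since $(\ell_k,x)$ essentially determines $y_k$,
$$B(k)=\iota(\ell_k\mid x)-\iota(\ell_k\mid x,y_k)+o(N)=\gamma k+O(\varepsilon^{1/4}N).$$
As $\varepsilon^{1/4}=\theta^{32}$, this proves (3.3). ∎

In §§4–6 we use this incidence with $N=16n$, where $n$ is a power of $2$. We choose $n$ last, large in terms of all other parameters.

## 4. A sumset inequality

For $F\in\{X,A,B\}$, put
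$$\tilde F(k)=\min_{k'\le k}\big(F(k')+2(k-k')\big).$$
This function is nondecreasing and $2$-Lipschitz, and it inherits the bounds (3.2) and (3.3). Since $\mathbb E\,2^{F(k)-F(k')}\le2^{k-k'}$, a union bound over $k'$ gives
$$\tilde F(k)\le F(k)\preceq\tilde F(k).\tag{4.1}$$

Intervals in §§4–5 have integer endpoints. Say that $F$ is *$\lambda$-rich* on $[u,u+r]$ if $F(u+h)-F(u)\ge\lambda h$ for all $0\le h\le r$.

Let $m\le\theta n$ be a power of $2$, and put
$$q=n/m,\qquad W_i=[im,(i+1)m],\qquad W_i^+=W_i\cup W_{i+1},\qquad\rho=\theta^{50}.$$
A pair $(i,j)$ with $0\le i,j<4q$ is *good at scale $m$* if the following holds for all $\xi,\alpha\ge\rho$. Whenever $\tilde X$ is $\xi$-rich on $[u,u+r]\subset W_i^+$ and $\tilde A$ is $\alpha$-rich on $[v,v+r]\subset W_j^+$, we have
$$\tilde B(u+v+r)-\tilde B(u+v)\ge\min\{1,\xi+\alpha\}\,r-\rho m.\tag{4.2}$$
Otherwise the pair is *bad*.

**Proposition 5.** *There is a power of two $m_0\ge(C_0+1)/\varepsilon$, independent of $n$, such that the following event has probability at least $1-2\varepsilon$. The bounds (3.2) and (3.3) hold, and at every dyadic scale $m\in[m_0,\theta n]$ there are at most $\theta^{26}q^2$ bad pairs, of which at most $\theta^{26}q$ have $i=0$.*

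*Proof.* Consider the $(u,v)$-rescaling. Write $Q=Q_{u,v}$ and $d(u,v)=\iota(x\mid Q_{u,v})$, and suppose $u+v+r\le N$.

The pair $(x_u,\ell)$ determines $(Q,\hat\ell_r)$. By (2.3), $(a_v,x,y_N)$ essentially determines $(Q,\hat p_h)$ for $h\le r$. So (2.1) gives
$$X(u+h)-X(u)\preceq\iota(\hat x_h\mid\hat\ell_r,Q),\qquad A(v+h)-A(v)\preceq\iota(\hat a_h\mid\hat p_h,Q).\tag{4.3}$$

Expanding $\iota(\hat\ell_r,x\mid Q)$ in two ways gives
$$\iota(\hat\ell_r\mid Q)=\iota(\hat\ell_r\mid Q,x)+d(u,v)-d(u,v+r).$$
By (2.3), $(Q,x)$ essentially determines $y_{u+v}$, and $(Q,x,y_{u+v+r})$ essentially determines $\hat p_r$. Hence
$$\iota(\hat\ell_r\mid Q,x)\le\iota(\hat p_r\mid Q,x)+\iota(\hat\ell_r\mid\hat p_r,Q,x)\preceq B(u+v+r)-B(u+v)+\iota(\hat\ell_r\mid\hat p_r,Q).$$
Thus the function $\hat g$ of the rescaled incidence satisfies
$$\hat g(r)\preceq B(u+v+r)-B(u+v)+d(u,v)-d(u,v+r).\tag{4.4}$$

The variables $Q_{u,v}$ and $Q_{u',v}$ determine each other up to $O(4^{|u-u'|})$ choices. So (2.1) also gives, for $v\le v'$,
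$$d(u,v')\preceq d(u,v),\qquad d(u,v)\preceq d(u',v)+4|u-u'|,\tag{4.5}$$
$$X(N)-X(u)\preceq d(u,v)\preceq\iota(x)-\iota(x_u).\tag{4.6}$$

Fix $m$ and $i$, and a set of $O(1/\rho)$ points $u'$ that is $\rho m/64$-dense in $W_i^+$. Put
$$D(u',j)=d(u',jm)-d(u',(j+2)m).$$
For each $j$, the following hold outside an event of probability $O_\theta(1/m)$.

- The polynomially many (in $m$) instances of (4.1) and (4.3)–(4.5) associated with $W_i^+\times W_j^+$ hold with error at most $\sqrt m$.
- The implication in Lemma 3, with $\zeta=\rho/16$, holds for every $(u,v)$-rescaling with $(u,v)\in W_i^+\times W_j^+$, every $r\in[\rho m,2m]$, and all $\xi,\alpha\in(0,1]\cap\frac\rho{16}\mathbb Z$.

Inequality (4.2) is trivial for $r<\rho m$. For larger $r$, round $\xi$ and $\alpha$ down to this grid. If $m_0$ is large, the left side of (4.2) is then at least
$$\min\{1,\xi+\alpha\}r-\tfrac34\rho m-D(u',j),$$
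where $u'$ is the chosen point nearest to $u$. So, outside the exceptional event, $(i,j)$ can be bad only if $D(u',j)>\rho m/4$ for some $u'$.

The sum $\sum_jD(u',j)$ telescopes. When (3.2) holds, both outer terms in (4.6) are $s(N-u)+O(\varepsilon N)$. By (4.5), the negative part of each $D(u',j)$ has expectation $O(1)$. Hence, when (3.2) holds,
$$\sum_jD(u',j)_+\le O(\varepsilon N)+Z,\qquad\text{where }Z\ge0\text{ and }\mathbb EZ=O(q).$$
The number of $j$ for which $(i,j)$ is bad is therefore at most $O(\varepsilon\rho^{-2}q)=O(\theta^{28}q)$ plus a nonnegative variable of expectation $O_\theta(q/m)$.

Apply Markov's inequality to this variable for $i=0$, and to the sum of these variables over $i$. The failure probabilities are $O_\theta(1/m)$. Their sum over dyadic $m\ge m_0$ is less than $\varepsilon$ if $m_0$ is large. ∎

## 5. Propagating linearity to bounded intervals

Fix an outcome in the event of Proposition 5. Until the end of the proof of Proposition 8, we drop the tildes.

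Say that $F$ *has slope $\ge\lambda$ on $J$ with error $e$* if $F(v)-F(u)\ge\lambda(v-u)-e$ for all $u\le v$ in $J$. At a given scale $m$, let $\bar F_i$ be the increment of $F$ on $W_i$, divided by $m$. For $\beta\in\{\theta,\theta^6,\theta^{25}\}$, let $F^*_\beta(W_i)$ be the largest $\lambda$ such that $F$ is $\lambda$-rich on some subinterval of $W_i$ of length $\beta m$.

**Lemma 6.** *If $\lambda\ge F^*_\beta(W_i)$, then $\bar F_i\le\lambda+2\beta$, and $F$ has slope $\ge\lambda$ on $W_i$ with error $(\lambda-\bar F_i+4\beta)m$.*

*Proof.* From any point of $W_i$ at distance at least $\beta m$ from its right end, we can step forward by some $h\in[1,\beta m]$ with increment at most $\lambda h$. Hence $F(v)-F(u)\le\lambda(v-u)+2\beta m$ for all $u\le v$ in $W_i$. Apply this to $W_i$ itself, and to the two complementary parts of a given subinterval. ∎

**Lemma 7.** *Let $(i,j)$ be good and $\xi,\alpha\ge2\theta$. Suppose that $X$ has slope $\ge\xi$ on $J\subset W_i^+$ with error $\beta^3m$, and that $A$ is $\alpha$-rich on $[v,v+\beta m]\subset W_j$. Then $B$ has slope $\ge\min\{1,\xi+\alpha\}$ on $J+v$ with error $8\beta m$. The same holds with the roles of $(X,i)$ and $(A,j)$ exchanged.*

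*Proof.* Let $[u,u_1]\subset J$ have length at least $2\beta m$. Let $u'$ minimise $X(u')-(\xi-\beta)u'$ on it. Then $u'-u\le\beta^2m$, and $X$ is $(\xi-\beta)$-rich on $[u',u'+\beta m]$. Repeat the construction from $u'+\beta m$.

In this way any subinterval of $J$ is covered, except for total length $4\beta m$, by at most $2/\beta$ nonoverlapping intervals of length $\beta m$ on which $X$ is $(\xi-\beta)$-rich. By (4.2) and $\rho\le\beta^2$, the increment of $B$ on the translate of each by $v$ is at least $(\min\{1,\xi+\alpha\}-2\beta)\beta m$. Sum these and use the monotonicity of $B$. The exchanged statement has the same proof, because (4.2) is symmetric. ∎

**Proposition 8.** *For every dyadic $m\in[m_0,\theta n]$:*

- *$(\mathrm P_m)$ For all but $\theta q$ indices $0\le i<2q$, $X$ has slope $\ge s$ on $W_i$ with error $\theta^4m$.*
- *$(\mathrm Q_m)$ For all but $\theta^6q$ indices $q<k\le2q$, we have $\bar B_k\le\gamma+\kappa/3$.*

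*Proof.* Statement $(\mathrm P_{\theta n})$ follows from (3.2). We assume $(\mathrm P_m)$ and prove $(\mathrm Q_m)$ and $(\mathrm P_{m/2})$.

By (3.3), on every interval of length $n$ the mean slopes of $A$ and $B$ are $\sigma+O(\theta^{30})$ and $\gamma+O(\theta^{30})$. Call $i\in[0,q)$ *regular* if $X$ has slope $\ge s$ on $W_i^+$ with error $\theta^3m$. By $(\mathrm P_m)$, all but $2\theta q$ of these indices are regular.

**Step 1.** *For all but $\theta^{25}q$ indices $k\in[q,4q)$, $B$ has slope $\ge s+\sigma/2$ on $W_k$ with error $8\theta m$.*

Consider the $q$ pairs $(i,j)$ with $0\le i<q$ and $i+j+1=k$. The numbers $\bar A_j\in[0,2]$ have mean $\sigma+O(\theta^{30})$, so at least $\sigma q/10$ of them are at least $3\sigma/4$. Hence at least $\theta q$ of the pairs have $i$ regular and, by Lemma 6, $A^*_\theta(W_j)\ge\sigma/2$.

If one of these pairs is good, Lemma 7 gives the claim, since $W_k\subset W_i^++v$ for every $v\in W_j$. So each exceptional $k$ accounts for at least $\theta q$ bad pairs.

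**Step 2.** *For all but $\theta^{25}q$ indices $j<2q$, we have $\bar A_j\le\sigma+\kappa/4$.*

All but $\theta^{25}q$ indices $j$ lie in at most $\theta q$ bad pairs. Suppose such a $j$ has $\bar A_j>\sigma+\kappa/4$. By Lemma 6, $A$ is $(\sigma+\kappa/5)$-rich on some $[v,v+\theta m]\subset W_j$. By Lemma 7, for all but $3\theta q$ indices $i<q$, the increment of $B$ on $W_i+v$ is at least $(\gamma+\kappa/5-8\theta)m$. So $B$ has mean slope at least $\gamma+\kappa/5-11\theta$ on $[v,v+n]$. This contradicts (3.3).

**Step 3.** *For all but $\theta^6q$ indices $j\in[q,2q)$, we have $\bar B_{j+1}\le\gamma+\kappa/3$, and there is $\alpha_j\le\sigma+\kappa/3$ such that $|\alpha_j-\bar A_j|\le\theta^{18}$ and $A$ has slope $\ge\alpha_j$ on $W_j$ with error $\theta^{18}m$.*

Take $\beta=\theta^{25}$ and $\alpha_j=\min\{A^*_\beta(W_j),\sigma+\kappa\}$. By (3.2), $X$ has slope $\ge s$ on $W_0^+$ with error $10\varepsilon m\le\beta^3m$. Here we use that the error in (3.2) is proportional to $k$ and not to $N$. This is the information supplied by the packing hypothesis at all scales.

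For all but $3\beta q$ indices $j\in[q,2q)$, the pair $(0,j)$ is good, Step 1 applies to $j+1$, and Step 2 applies to $j$. For these $j$,
$$\bar B_{j+1}\ge s+\alpha_j-8\beta\ge s+\bar A_j-10\beta.\tag{5.1}$$
The first inequality follows from Lemma 7 if $\alpha_j\ge\sigma/4$ (note that $s+\alpha_j\le1$), and from Step 1 otherwise. The second follows from Lemma 6 and Step 2.

The numbers $\bar B_{j+1}-s-\bar A_j$, for $q\le j<2q$, are bounded and have mean $O(\theta^{30})$. By (5.1), their mean absolute value is $O(\theta^{25})$. So, after discarding $O(\theta^7q)$ further indices, they are at most $\theta^{18}/2$.

For the remaining $j$, (5.1) gives
$$-2\beta\le\alpha_j-\bar A_j\le\theta^{18}/2+8\beta.$$
Step 2 now gives the stated upper bounds for $\bar B_{j+1}$ and $\alpha_j$. In particular $\alpha_j=A^*_\beta(W_j)$, and Lemma 6 gives the slope statement. This proves Step 3 and $(\mathrm Q_m)$.

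**Step 4.** *$(\mathrm P_{m/2})$ holds.*

Take $\beta=\theta^6$. All but $\theta^{20}q$ indices $i<2q$ lie in at most $\beta q$ bad pairs. For such an $i$, put $\xi=\min\{X^*_\beta(W_i),s+\kappa/8\}$, and choose $[u,u+\beta m]\subset W_i$ on which $X$ is $\xi$-rich.

Suppose $\xi\ge s$. For all but $O(\beta q)$ indices $j\in[q,2q)$, the pair $(i,j)$ is good, Step 3 applies to $j$, and Step 1 applies to $i+j$ and $i+j+1$. For these $j$, the increment of $B$ on $W_j+u$ is at least $(\xi+\alpha_j-8\beta)m$. If $\alpha_j\ge\sigma/4$, this is the exchanged form of Lemma 7, as $\beta^3=\theta^{18}$ and $\xi+\alpha_j\le1$. If $\alpha_j<\sigma/4$, it follows from Step 1, as $s+\sigma/2-16\theta\ge\xi+\alpha_j$. Summing over $j$ gives
$$\gamma\ge\xi+\sigma-O(\beta).$$

It follows that $X^*_\beta(W_i)\le\lambda:=s+C\beta$ for all the indices $i$ under consideration, with $C$ absolute. For these indices, Lemma 6 gives $\lambda-\bar X_i\ge-2\beta$. By (3.2), the mean of $\lambda-\bar X_i$ over all $i<2q$ is $O(\beta)$. Hence its mean absolute value is $O(\beta)$, and $\lambda-\bar X_i\le\theta^4/4$ outside $O(\theta^2q)$ indices.

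By Lemma 6, $X$ has slope $\ge s$ on $W_i$ with error $\theta^4m/2$ for all but $\theta q$ indices $i<2q$. Halving each $W_i$ gives $(\mathrm P_{m/2})$. ∎

We now return to the random function $B(k)=\iota(y_k\mid x)$. Put $M=\theta^{-3}m_0$ and $\lambda_0=\gamma+\kappa/3$. Let $l$ be an independent uniform integer in $[n,2n)$. Then
$$\mathbb E\big(B(l+M)-B(l)-\lambda_0M\big)_+=O(\theta^3M).\tag{5.2}$$
Indeed, by (4.1), replacing $B$ with $\tilde B$ costs $O(1)$. The complement of the event in Proposition 5 contributes $O(\varepsilon M)$. On that event, split $[l,l+M]$ into intervals $W_k$ of length $m_0$ and two end pieces. The end pieces contribute at most $4m_0$. The exceptional intervals in $(\mathrm Q_{m_0})$ contribute $O(\theta^6M)$ on average over $l$.

## 6. Saturation

The number $M$ does not depend on $n$. We show that for large $n$,
$$\mathbb E\big(B(l+M)-B(l)-\lambda_0M\big)_+\ge\kappa^2M/2.\tag{6.1}$$
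This contradicts (5.2) and so proves the lower bound in Theorem 1.

Take $\delta_0$ from Theorem B for $(\theta,M)$. Choose $w$ large in terms of $\theta,C_0,M,\delta_0$, and put $T=6^{w^3}w$. Terms $o(1)$ refer to $n\to\infty$. Let $\langle\cdot\rangle$ denote the average over $n\le k<2n$.

**Step 1: two nearby directions.** Put $z=x_T$ and $\pi=az+b$. The numbers
$$\bar h_i=\big\langle H(\pi_{k+1}\mid\pi_k,a_{k-i},z)\big\rangle,\qquad0\le i\le T,$$
lie in $[0,1]$ and are nondecreasing in $i$. So there is $R=2\cdot6^ew$, with $e$ an integer in $[0,w^3)$, such that $\bar h_{3R}-\bar h_{R/2}\le w^{-3}$.

Given $(\ell,x)$, sample $z'$ from the conditional law of $z$ given $(\ell,x_R)$, and put $\pi'=az'+b$. Then $(\ell,z,z')$ and $(\ell,z',z)$ have the same law, and $|z-z'|<2^{-R}$.

Let $G$ be the event $|z-z'|\ge2^{-2R}$. Since $z,z'$ are conditionally i.i.d., Cauchy–Schwarz and (3.2) give
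$$\mathbb P(G^c)\le3\,\mathbb P(z_{2R}=z'_{2R})=3\,\mathbb E\,2^{X(R)-X(2R)}\le6\varepsilon.$$

Let $H'$ and $I'$ denote entropy and mutual information given the value of $(z,z')$. Put
$$h_i=\big\langle H'(\pi_{k+1}\mid\pi_k,a_{k-i})\big\rangle,$$
and define $h_i'$ in the same way from $\pi'$. Both are functions of $(z,z')$ and are nondecreasing in $i$. The partitions generated by $(\pi_k,a_{k-i})$ refine as $k$ increases, so the chain rule gives $0\le\bar h_i-\mathbb Eh_i\le H(z')/n\le T/n$. Together with the symmetry of $G$, this yields
$$\mathbb E\,1_G(h'_{3R}-h_{R/2})=\mathbb E\,1_G(h_{3R}-h_{R/2})\le2w^{-3}.\tag{6.2}$$

**Step 2: a convolution with little entropy growth.** On $G$, define $i\in[R,2R)$ by $2^{-i-1}\le|z-z'|<2^{-i}$. Off $G$, put $i=R$. Let $k$ be independent and uniform in $[n,2n)$, and put $j=k-i$. A subscript $\mathcal C$ will indicate conditioning on the value of $\mathcal C=(z,z',k,\pi_k,a_j)$.

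On $G$, define
$$U=2^k(\pi_{k+2w}-\pi_k),\qquad V=2^k(z'-z)(a_{j+w}-a_j),$$
and translate $V$ into $[0,1)$ by a constant depending on $\mathcal C$. Up to such a constant, $U+V=2^k\pi'+O(2^{-w})$.

Fix a value of $(z,z')$ in $G$. Note that $R/2\le i-w$ and $i+2w\le3R$. Expand one digit at a time, and use that a bounded shift of $k$ changes the averages by $o(1)$. This gives
$$\big\langle I'(\pi_{k+2w};a_{j+w}\mid\pi_k,a_j)\big\rangle=\sum_{r=0}^{2w-1}(h_{i+r}-h_{i+r-w})+o(1)\le2w(h_{3R}-h_{R/2})+o(1),$$
$$\big\langle H'(\pi_{k+w}\mid\pi_k,a_j)\big\rangle\ge wh_{R/2}-o(1),$$
$$\big\langle H'(\pi'_{k+w}\mid\pi_k,a_j)\big\rangle\le wh'_{3R}+O(1).$$
The last line uses that $(\pi_k,a_j)$ essentially determines $\pi'_k$. By (6.2),
$$\mathbb E\,1_GI_{\mathcal C}(U;V)=O(w^{-2}),\qquad\mathbb E\,1_G\big[H_{\mathcal C}((U+V)_w)-H_{\mathcal C}(U_w)\big]\le O(1).\tag{6.3}$$

Now replace the conditional law of $(U,V)$ by the product of its marginals. The variable $(U+V)_w$ takes at most $2^{w+1}$ values. By Pinsker's inequality and the continuity of entropy in total variation, its entropy changes by $O(1+w\sqrt{I_{\mathcal C}(U;V)})$. So the second bound in (6.3) also holds for the product law.

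For the product law, the expression in square brackets is always at least $-O(1)$. By Markov's inequality, the product law therefore satisfies the hypothesis of Theorem B on $G$, except with probability $O(1/(\delta_0w))\le\theta$.

**Step 3: $V$ has positive entropy.** We have
$$y-\pi=a_j(x-z)+O(2^{-j-T}),\qquad j+T\ge k+2w.\tag{6.4}$$
In particular, $(a_j,x,y_N)$ essentially determines $\pi_k$. Also, since $2^i|z-z'|\in[1/2,1)$, we have $H_{\mathcal C}(V_w)\ge H_{\mathcal C}(a_{j+w})-O(1)$. Thus, given a value of $(z,z')$ in $G$, the mean of $H_{\mathcal C}(V_w)$ is at least
$$\big\langle H'(a_{j+w}\mid a_j,x,y_N)\big\rangle-O(1)\ge\frac wnH'(a_{2n}\mid a_n,x,y_N)-O(1).$$
The last entropy is at most $n$, and its expectation is at least $\mathbb E[A(2n)-A(n)]-T$. By (3.3) and $\mathbb P(G^c)\le6\varepsilon$,
$$\mathbb E\,1_GH_{\mathcal C}(V_w)\ge(\sigma-\theta)w.$$

Let $r$ be independent and uniform in $\{1,\dots,w\}$, and put $l=k+r$. Apply (2.2) conditionally on $\mathcal C$. With probability at least $\sigma-7\theta$, the entropy of $\pi_{l+M}$ given the value of $(\pi_l,a_j,z,z')$ exceeds $(1-\theta)M$. For each $k,r$ put
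$$Y=\iota(\pi_{l+M}\mid\pi_l,a_j,z,z').$$
Jensen's inequality and $1-\lambda_0\ge2\kappa/3$ give
$$\mathbb E(Y-\lambda_0M)_+\ge(\sigma-7\theta)(1-\theta-\lambda_0)M\ge0.6\,\kappa^2M.\tag{6.5}$$

**Step 4: return to $B$.** Put $Y'=\iota(\pi_{l+M}\mid\pi_l,a_j,x,z')$. By (2.1) and (6.4),
$$Y'\preceq Y,\qquad Y'\preceq B(l+M)-B(l).$$
Fix $z,z',r$. Applying the chain rule along each residue class of $k$ modulo $M$ gives
$$\big\langle I'(\pi_{l+M};x\mid\pi_l,a_j)\big\rangle\le\frac MnI'(\ell;x).$$
By (3.2) and $\iota(x)\preceq N$, we have $I(\ell;x)=\mathbb E[\iota(x)-X(N)]=O(\varepsilon N)$. Therefore
$$\mathbb E(Y-Y')\le\frac MnI(\ell;x\mid z,z')\le\frac Mn\big(I(\ell;x)+T\big)=O(\varepsilon M).$$
Since $Y'\preceq Y$ and $\varepsilon M\ge1$, it follows that $\mathbb E|Y-Y'|=O(\varepsilon M)$.

So we may replace $Y$ by $B(l+M)-B(l)$ in (6.5) at a cost of $O(\varepsilon M)$. The law of $l$ is within $o(1)$, in total variation, of the uniform law on $[n,2n)$. This proves (6.1), and with it the lower bound in Theorem 1. ∎

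## 7. The upper bound

The bound $\mathfrak p(s,t)\le s+\min\{t,1\}$ shows that $\mathfrak p(s,t)-(s+\gamma)\le\min\{\sigma,1-\gamma\}$. It remains to prove that $\mathfrak p(s,t)\le t/2+O(s^{1/4})$ for small $s$.

For $S\subset\mathbb N$, put
$$K(S)=\Big\{\sum_{k\in S}e_k2^{-k}:e_k\in\{0,1\}\Big\}.$$
It is standard that the Hausdorff and upper box dimensions of $K(S)$ are the lower and upper densities of $S$.

Let $D=\lfloor(2s)^{-1/4}\rfloor\ge4$ and $P_l=D^{2l-1}$. Define the sets of integers
$$S_A=\bigcup_{l\ge1}\{j\in[D^{2l},D^{2l+2}):\ j\bmod P_l<tP_l/2\},$$
$$S_X=\bigcup_{l\ge1}\{i\in[D^{2l+1},D^{2l+1}+D^{2l}):\ i\bmod P_l<P_l/D\},$$
$$S_B=\bigcup_{h\ge1}[D^h,D^h+2D^{h-1})\ \cup\ \bigcup_{l\ge1}\Big\{k\in[D^{2l},D^{2l+2}):\ k\bmod P_l<\big(\tfrac t2+\tfrac1D\big)P_l\Big\}.$$

The lower density of $S_A$ is at least $t/2$. The $l$-th block of $S_X$ has $D^{2l-1}$ elements, so $S_X$ has lower density at least $D^{-4}/2\ge s$. The upper densities of $S_X$ and $S_B$ are at most $3/D$ and $t/2+5/D$.

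Clearly $S_A\subset S_B$. To see that $S_X+S_A\subset S_B$, take $i$ in block $l'$ of $S_X$ and $j$ in block $l$ of $S_A$.

- If $l<l'$, then $i+j\in[D^{2l'+1},D^{2l'+1}+2D^{2l'})$.
- If $l\ge l'$, then $i\bmod P_l<P_l/D$ and $D^{2l}\le i+j<D^{2l+2}+2D^{2l+1}$.

In both cases $i+j\in S_B$.

Let $Y=\{ax+b:a,b\in K(S_A),\ x\in K(S_X)\}$. Every element of $Y$ has the form $\sum_{k\in S_B}c_k2^{-k}$ with integers $0\le c_k\le k$. The terms with $k>n$ sum to $O(n2^{-n})$. The set $S_B\cap[1,n]$ consists of $O_D(\log n)$ intervals $J$ of integers, and the terms in each $J$ have at most $n2^{|J|}$ possible sums. So $Y$ can be covered by
$$n^{O_D(\log n)}\,2^{|S_B\cap[1,n]|}$$
intervals of length $2^{-n}$. Hence $\overline{\dim}_BY\le t/2+5/D$.

The compact set $E=K(S_X)\times Y$ meets each line with $(a,b)\in K(S_A)^2$ in dimension at least $s$, and $\dim_HK(S_A)^2\ge t$. Thus $E$ is an $(s,t)$-Furstenberg set, and
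$$\dim_PE\le t/2+8/D=t/2+O(s^{1/4}).$$
This completes the proof of Theorem 1. ∎

**Remark.** Take $t=1$ and $D$ large. The compact set $K(S_A)^2$ has Hausdorff dimension at least $1$, yet its projections have upper box dimension at most $1/2+5/D$ in a set of directions of positive Hausdorff dimension. So the zero-dimensionality of the exceptional directions for upper box dimension, known for Ahlfors regular sets [O2, Wu], does not extend to all compact sets. That extension was suggested as plausible in [O2, §1].
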